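\documentclass[12pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pol}{\mathcal{P}}
\newtheorem{definition}{Definition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\begin{document}
\begin{center}
{\bf Optimal Stencils on Boundedly Many Nodes}

Claude. Autonomous unpublished manuscript
\end{center}
{\bf Abstract}:
This paper proves that optimal recovery of a function value or a derivative in Sobolev space $W_2^m(\R^d)$ from $N$ scattered nodes can be made sparse without loss. There is a number $k$, depending only on $m$ and $d$, such that every finite node set carries a {\em random} stencil on at most $k$ nodes whose worst-case root mean square error {\em equals} the error of the optimal stencil on all $N$ nodes. Nothing is assumed about the geometry of the nodes. The best fixed selection of $n\ge k$ nodes loses at most a factor of order $\sqrt{N/n}$, and this loss does occur if $d\ge2$ and $m>d/2+1$. The same technique yields a {\em finiteness principle} for $W_2^m(\R^d)$: the squared norm of the minimal interpolant is equivalent to a sum of $4N$ squares of stencils on boundedly many nodes. Thus all inverse Whittle-Mat\'ern kernel matrices are uniformly spectrally equivalent to matrices with ${\cal O}(N)$ nonzero entries. Finiteness principles also follow for fractional Sobolev spaces and for Zygmund spaces of all orders. The common source is a theorem that splits any stencil into short ones, with bounded cancellation at every place and scale.

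\section{Introduction}\label{SecIntro}
Let $\lambda$ evaluate a function, or one of its derivatives of order $s$, at a point, and let $X=\{x_1,\ldots,x_N\}\subset\R^d$ be a set of {\em nodes}. Meshless finite difference methods replace $\lambda(u)$ by a weighted sum of nodal values and commit the error
\begin{equation}\label{eqerr}
\epsilon_a(u):=\lambda(u)-\sum_{j=1}^Na_ju(x_j).
\end{equation}
In $W_2^m(\R^d)$ with $m>s+d/2$, the smallest worst-case error
\begin{equation}\label{eqopt}
e_X:=\min_{a\in\R^N}\|\epsilon_a\|_{W_2^m(\R^d)^*}
\end{equation}
is attained by weights $a^*$ that come from kernel interpolation. In general all $N$ of them are nonzero, while applications can afford only a few.

Davydov and Schaback \cite{DS} showed that sparsity costs nothing in terms of {\em rates}. On shrinking node sets $hX$, the best possible behavior $h^{m-s-d/2}$ is already reached by exactness on polynomials of order $\lfloor m-d/2\rfloor+1$, and this needs only boundedly many nodes. They left open the factor in front of the rate, which may dominate if the nodes are irregular. Sparse stencils can be selected by $\ell_1$ minimization \cite{DSmin} or greedily \cite{Sgreedy}, but these methods come with no comparison to $e_X$ that is uniform in $X$. The observation that a few nodes do almost as well as all of them is called the {\em screening effect} in statistics. Its quantitative versions in \cite{Stein,SSO} concern grids or quasi-uniform nodes.

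We ask how many nodes are needed to reach $e_X$ itself, on an {\em arbitrary} set $X$. The answer depends on whether the nodes may be drawn at random. Section \ref{SecOpt} will provide a number $k=k(m,d)$ and, for all $X$ and $\lambda$, a random vector $a$ with mean $a^*$ and at most $k$ nonzero entries such that
\begin{equation}\label{eqmain}
\sup_{\|u\|_{W_2^m(\R^d)}\le1}\bigl(\E\,|\epsilon_a(u)|^2\bigr)^{1/2}=e_X.
\end{equation}
There is no constant on the right-hand side. Section \ref{SecPH} carries this over to polyharmonic kernels, where the stencils are scalable. For a fixed choice of $n\geq k$ nodes we get
\begin{equation}\label{eqdet}
\min_{Y\subseteq X,\ |Y|\le n}e_Y\le\sqrt{1+kN/n}\;e_X,
\end{equation}
and Section \ref{SecExa} shows that the order $\sqrt{N/n}$ cannot be improved if $d\ge2$ and $m>d/2+1$. In that range, no deterministic selection of boundedly many nodes can be near-optimal on all node sets.

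A second question is whether short stencils can measure the Sobolev norm of data $f\in\R^N$. If $A_X$ is the kernel matrix, the minimal interpolant has squared norm $f^TA_X^{-1}f$. Section \ref{SecNorm} proves
\begin{equation}\label{eqsparse}
c\,f^TA_X^{-1}f\le\sum_{i=1}^{4N}|\sigma_i(f)|^2\le f^TA_X^{-1}f\quad\hbox{for all }f\in\R^N,
\end{equation}
where $c=c(m,d)>0$ and each linear functional $\sigma_i$ involves at most $k$ nodes. For $d=1$ and integer $m$, divided differences do this job \cite{dB}. For $d\geq 2$, sparse approximate inverses of kernel matrices have a long practical history, from \cite{DLR} to \cite{GO}, and \eqref{eqsparse} says that uniformly good ones always exist.

In the theory of Whitney's extension problem, statements like \eqref{eqsparse} are {\em finiteness principles}. Shvartsman \cite{Sh87} proved one for the Zygmund space of order one, Brudnyi and Shvartsman \cite{BS} for $C^{1,\omega}$, and Fefferman \cite{F1,F2} for H\"older spaces of all orders. For Sobolev spaces with integrability $p>d$, Fefferman, Israel and Luli \cite{FIL} express the norm of data by ${\cal O}(N)$ functionals, which may share auxiliary sums of unbounded length. Their condition excludes $p=2$ for all $d\ge2$. Second order Sobolev spaces in the plane are treated in \cite{Sh14} and in the recent preprint \cite{Planar}, and we claim no priority for \eqref{eqsparse} when $m=d=2$. Our principle covers the spaces $B^m_{p,p}(\R^d)$ for all $d$, all $1<p\le\infty$ and all real $m>d/p$.

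After fixing notation in Section \ref{SecSpa}, we do the main work in Sections \ref{SecPol} and \ref{SecSob}. The first splits long stencils into short ones by elimination on polynomial moments, and the second converts this into norm estimates.

\section{Sparsity and Smoothness}\label{SecSpa}
Let $U$ be the Besov space $B^m_{p,p}(\R^d)$ with
$$
1<p\le\infty,\qquad 1/p+1/p'=1,\qquad \nu:=m-d/p>0.
$$
The main case is $p=2$. Then $U=W_2^m(\R^d)$, and we use the norm
$\|u\|_U^2=\int|\hat u(\omega)|^2(1+\|\omega\|_2^2)^m\,d\omega$
that belongs to the Whittle-Mat\'ern kernel. For $p=\infty$ we get H\"older spaces if $m$ is not an integer, and Zygmund spaces if it is. The space $U$ is embedded into all H\"older spaces of order less than $\nu$. Therefore
$$
\lambda(u)=\sum_{|\alpha|\le s}\lambda_\alpha\,\partial^\alpha u(0),\qquad s<\nu,
$$
is continuous on $U$, and we always assume $\lambda\ne0$ to be of this form. Constants $C$ and $c$ are positive and depend only on $m,\,d,$ and $p$.

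\begin{definition}
\begin{enumerate}
\item A {\em stencil} on $X$ is a weight vector $a\in\R^N$. Unlike in \cite{DS}, it need not be scalable.
\item A {\em random stencil} is a random vector $a$ in $\R^N$, chosen without knowledge of $u$. It is {\em $n$-sparse} if it never has more than $n$ nonzero entries.
\item Its {\em error} in $W_2^m(\R^d)$ is the left-hand side of \eqref{eqmain}.
\end{enumerate}
\end{definition}

We need two standard facts on $U$. Let $\Pol$ be the space of $d$-variate polynomials of order $q:=\lfloor m\rfloor+1$, i.e.\ of degree less than $q$, and let $D:=\dim\Pol$. A {\em box} of {\em level} $l=l(Q)\in\{0,1,\ldots\}$ is a cube $Q=2^{-l}(j+[-3,3]^d)$ with $j\in\Z^d$, and $3Q$ is the concentric cube with three times the side length. The norm
$$
|\varphi|_Q:=\sum_{|\alpha|\le q}\frac{2^{-l|\alpha|}}{\alpha!}\|\partial^\alpha\varphi\|_{L_\infty(Q)}
$$
is submultiplicative by the Leibniz rule. A {\em bump} for $Q$ is a smooth function $\varphi$ supported in $Q$ with $|\varphi|_Q\le1$. Local smoothness is measured by the seminorms
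$$
\omega_Q(u):=2^{l\nu}\inf_{P\in\Pol}\|u-P\|_{L_\infty(3Q)}\ \hbox{ if }l\ge1,\qquad
\omega_Q(u):=\|u\|_{L_\infty(3Q)}\ \hbox{ if }l=0.
$$

\begin{lemma}\label{lemU}
For all $u\in U$, all bumps $\varphi_Q$ and all finitely supported real sequences $(t_Q)$ indexed by boxes,
\begin{align}
\|(\omega_Q(u))_Q\|_{\ell_p}&\le C\|u\|_U,\label{eqosc}\\
\Bigl\|\sum_Qt_Q2^{-l(Q)\nu}\varphi_Q\Bigr\|_U&\le C\|(t_Q)_Q\|_{\ell_p}.\label{eqatom}
\end{align}
\end{lemma}
\begin{proof}
Inequality \eqref{eqatom} is one half of the atomic decomposition theorem, which needs no vanishing moments for $m>0$ and $p\geq1$ \cite[Section 1.5]{Tr}.

For \eqref{eqosc}, expand $u=\sum_{j\ge0}u_j$ into compactly supported $C^q$ wavelets, where $u_j$ collects those of level $j$, normalized to height $2^{-j\nu}$. If $\beta_j$ is the $\ell_p$ norm of the coefficients of $u_j$, then $\|(\beta_j)\|_{\ell_p}\le C\|u\|_U$ \cite[Section 3.1]{Tr}. Consider the $\ell_p$ norm of $\omega_Q(u_j)$ over the boxes of level $l$. For $j\ge l$ we take $P=0$ and get the bound $C2^{(l-j)\nu}\beta_j$, because each wavelet meets boundedly many cubes $3Q$. For $j<l$, Taylor's formula gains a factor $2^{(j-l)q}$, and each wavelet meets at most $C2^{(l-j)d}$ cubes. This gives the bound $C2^{(l-j)(m-q)}\beta_j$. Both factors decay geometrically in $|l-j|$, and Young's inequality finishes the proof.
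\end{proof}

\section{Splitting on Polynomials}\label{SecPol}
A long stencil is accurate because its weights cancel on polynomials, at many places and on many scales. We want to write it as a sum of short stencils that have all of these cancellations built in. We first do this on a tree, writing $w\preceq v$ if $w$ is $v$ or a descendant of $v$.

\begin{definition}
\begin{enumerate}
\item A {\em box tree} is a finite rooted tree whose vertices $v$ carry boxes $Q_v$ and whose leaves $\ell$ also carry linear functionals $\phi_\ell$ on $\Pol$. The box of a child lies in the box of its parent and has the next level. Different vertices may carry the same box.
\item A {\em load} $\mu$ assigns to each leaf $\ell$ an element $\mu(\ell)$ of a real normed space $V$. It is {\em scalar} if $V=\R$. Its {\em length} is the number of leaves with $\mu(\ell)\ne0$.
\item The {\em moments} of $\mu$ at a vertex $v$ and their norm are
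$$
\mu_v(P):=\sum_{\ell\preceq v}\phi_\ell(P)\mu(\ell),\qquad
\|\mu\|_v:=\sup_{P\in\Pol,\ \|P\|_{L_\infty(Q_v)}\le1}\|\mu_v(P)\|.
$$
\end{enumerate}
\end{definition}

\begin{theorem}\label{theTree}
Let $\mu$ be a load on a box tree, and let positive numbers $g_v\ge\|\mu\|_v$ be given. Then $\mu$ is a finite sum $\sum_ic_i\sigma_i$ with $c_i\in V$ and scalar loads $\sigma_i$ of length at most
$$
k_0:=(D+1)^{2^D},
$$
such that
\begin{equation}\label{eqtree}
\sum_i\|c_i\|\,\|\sigma_i\|_v\le Cg_v\quad\hbox{for all vertices }v.
\end{equation}
The constant depends only on $q$ and $d$.
\end{theorem}

The proof moves from the leaves to the root. Whenever the pieces found so far cancel too much, they are recombined by Gaussian elimination. This makes them longer, but it also raises a rank that cannot exceed $2^D$. Ranking sets of monomials is borrowed from Fefferman's induction in \cite{F1}, and gaining a dimension by combining constraints goes back to the selection theorems used in \cite{Sh87,BS}.

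\begin{proof}
Order the monomials $x^{\alpha_1},\ldots,x^{\alpha_D}$ of $\Pol$ by nondecreasing degree. Given a vertex $v$ of level $l$ and a point $z\in Q_v$, a load $\sigma$ has the {\em coordinates}
$$
[\sigma]_j:=\sigma_v\bigl((2^l(\cdot-z))^{\alpha_j}\bigr),\qquad1\le j\le D.
$$
By scaling and equivalence of norms on $\Pol$, there is $K=K(q,d)\ge1$ with
\begin{equation}\label{eqK}
K^{-1}\|\sigma\|_v\le\max_j\|[\sigma]_j\|\le K\|\sigma\|_v.
\end{equation}

{\em Chains and terms.}
A set $I\subseteq\{1,\ldots,D\}$ has the {\em rank} $r(I):=\sum_{i\in I}2^{D-i}$, which is less than $R:=2^D$. The rank determines $I$, and
\begin{equation}\label{eqrank}
I^j:=\{i\in I:i<j\}\cup\{j\}\quad\hbox{satisfies}\quad r(I^j)>r(I)\quad\hbox{if }j\notin I.
\end{equation}
A {\em chain} at $v$ consists of a point $z\in Q_v$, a set $I$, and scalar loads $\sigma^i,\ i\in I$, on the leaves $\ell\preceq v$, such that
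\begin{equation}\label{eqchain}
[\sigma^i]_i=1,\qquad[\sigma^i]_j=0\ \hbox{ for }j\in I,\ j<i,\qquad|[\sigma^i]_j|\le1\ \hbox{ for all }j,
\end{equation}
and such that $\sigma^i$ has length at most $(D+1)^{r(I\cap[1,i])}$. Its {\em size} at $w\preceq v$ is $\beta_w:=\max_{i\in I}\|\sigma^i\|_w$, or zero if $I$ is empty. Each initial part of a chain is again a chain.

An {\em open term} at $v$ is a load $c\,\sigma^{\max I}$ with $c\in V$, together with a nonempty chain ending in $\sigma^{\max I}$. It has rank $r(I)$, {\em mass} $\|c\|$, and {\em cost} $\|c\|\beta_w$ at $w\preceq v$. By \eqref{eqK}, its cost at $v$ lies between $K^{-1}$ and $K$ times its mass. A {\em closed term} is a load $c\,\sigma$, where $\sigma$ is scalar of length at most $k_0=(D+1)^R$, lives on the leaves $\ell\preceq v$, and has $\sigma_v=0$. It has rank $R$ and cost $\|c\|\,\|\sigma\|_w$.

{\em Promotion.}
Take a chain at $v$, possibly empty, and a scalar load $\tau$ on the leaves $\ell\preceq v$ of length at most $(D+1)^{r(I)+1}$, with $[\tau]_i=0$ for all $i\in I$. Let $t:=\max_j|[\tau]_j|$. Then each $c\,\tau$ is a term of rank larger than $r(I)$, with cost at most
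\begin{equation}\label{eqprom}
\|c\|\max(\|\tau\|_w,\,t\beta_w).
\end{equation}
Indeed, for $t=0$ it is a closed term. Otherwise $t$ is attained at some $j\notin I$, and we use the chain on $I^j$ with the new last member $\tau/[\tau]_j$ and the coefficient $[\tau]_jc$. The bound on the length follows from \eqref{eqrank}.

{\em The invariant.}
Put
$$
K_1:=2^DK^2,\qquad\Lambda_1:=1,\qquad\Lambda_{r+1}:=6\cdot2^qK_1R\,\Lambda_r^2.
$$
For a finite family of terms, let $\Phi_w$ be the sum of their costs at $w$, each divided by $\Lambda_r$, where $r$ is the rank of the term. We prove by induction from the leaves that the restriction of $\mu$ to the leaves $\ell\preceq v$ is a finite sum of terms at $v$ with
\begin{equation}\label{eqinv}
\Phi_w\le KR\Lambda_R\,g_w\quad\hbox{for all }w\preceq v.
\end{equation}
At the root, this gives \eqref{eqtree} with $C=KR\Lambda_R^2$. At a leaf, it follows by promotion with the empty chain. For any other vertex $v$ we proceed in two steps.

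{\em Step 1: Moving terms from a child to $v$.}
Closed terms stay closed. For an open term, keep the point $z$ and let $n:=\max I$. The change of level multiplies the $j$-th coordinate of each load by $2^{-|\alpha_j|}$. Replace each $\sigma^i$ by $2^{|\alpha_i|}\sigma^i$ and $c$ by $2^{-|\alpha_n|}c$. The load $c\,\sigma^n$ is unchanged, and $\|c\|\beta_w$ does not grow, since $|\alpha_i|\le|\alpha_n|$. The first two conditions in \eqref{eqchain} now hold at $v$. Moreover, $|[\sigma^i]_j|$ is at most $1$ for $j\ge i$ and at most $2^q$ for all $j$. If the third condition holds as well, we have a term at $v$ of the same rank.

If not, take the smallest $i\in I$ that violates it, and let $j$ maximize $|[\sigma^i]_j|$. Then $j<i$ and $j\notin I$. With the last member $\sigma':=\sigma^i/[\sigma^i]_j$ we get a chain on $I^j$ at $v$, of size at most $\beta_w$. Write
$$
c\,\sigma^n=([\sigma^n]_jc)\,\sigma'+c\,\tau,\qquad\tau:=\sigma^n-[\sigma^n]_j\sigma'.
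$$
The first summand is an open term for the new chain. The load $\tau$ has length at most $2(D+1)^{r(I)}$, and its coordinates vanish on $I^j$ and are bounded by $2^{q+1}$. So the second summand can be promoted with the new chain. Both terms have rank larger than $r(I)$, and together they cost at most $3\cdot2^q\|c\|\beta_w$. Since $\Lambda_{r+1}\ge3\cdot2^q\Lambda_r$, no $\Phi_w$ grows.

We pool the terms from all children of $v$. A term has cost zero in the subtrees of the other children, and therefore \eqref{eqinv} holds for all $w\ne v$.

{\em Step 2: Removing cancellation at $v$.}
For $1\le r<R$ let $M_r$ be the total mass of the terms of rank $r$, and put $M_R:=g_v$. If $\Lambda_rM_r$ is maximal for $r=R$, then \eqref{eqinv} holds at $v$ too, and we stop.

Otherwise let $r<R$ be a maximizer. We shall replace all terms $T$ of rank at most $r$. Write them as $c_T\tau_T$, where $\tau_T$ is the last member of the chain. Let $\mu'$ be their sum, and let $\Gamma_w$ be their total cost at $w$. The moments of $\mu'$ at $v$ are those of $\mu$ minus those of the open terms of higher rank. Thus the choice of $r$ implies
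\begin{equation}\label{eqmass}
\sum_T\|c_T\|\le R\Lambda_rM_r,\qquad
\|\mu'\|_v\le K\sum_{r'=r+1}^RM_{r'}\le KR\frac{\Lambda_r}{\Lambda_{r+1}}M_r.
\end{equation}

The terms $S$ of rank exactly $r$ serve as pivots. Let $S$ have the chain $(\sigma_S^i)_{i\in I}$ of size $\beta^S_w$, and give it the weight $\pi_S:=\|c_S\|/M_r$. Then
\begin{equation}\label{eqpivot}
\sum_S\pi_S=1,\qquad\sum_S\pi_S\beta_w^S\le\Gamma_w/M_r.
\end{equation}
For any load $\tau$ there are unique coefficients $\gamma_S^i(\tau)$, linear in $\tau$, such that $\tau-\sum_i\gamma^i_S(\tau)\sigma_S^i$ has vanishing coordinates on $I$, taken at the point $z$ of $S$. The system is triangular by \eqref{eqchain}, and forward substitution gives
\begin{equation}\label{eqtri}
\sum_i\|\gamma_S^i(\tau)\|\le(2^D-1)K\|\tau\|_v.
\end{equation}
The replacement is
\begin{equation}\label{eqreplace}
\mu'=\sum_{S,T}\pi_Sc_T\Bigl(\tau_T-\sum_{i\in I}\gamma_S^i(\tau_T)\sigma_S^i\Bigr)
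+\sum_S\sum_{i\in I}\pi_S\gamma_S^i(\mu')\,\sigma_S^i.
\end{equation}

Each bracket has length at most $(D+1)^{r+1}$. By $\|\tau_T\|_v\le K$ and \eqref{eqtri}, its coordinates are bounded by $K_1$, and its norm at $w$ by $\|\tau_T\|_w+K_1\beta_w^S$. We promote it with the chain of $S$. By \eqref{eqprom}, \eqref{eqmass} and \eqref{eqpivot}, the first sum then consists of terms of rank larger than $r$ with total cost at most
$$
\Gamma_w+K_1R\Lambda_r\Gamma_w\le2K_1R\Lambda_r\Gamma_w.
$$
The second sum consists of open terms whose chains are initial parts of the pivot chains. Their ranks may be small, but by \eqref{eqmass}, \eqref{eqpivot} and \eqref{eqtri} their total cost is at most $K_1R\Lambda_r\Gamma_w/\Lambda_{r+1}$. Altogether the new terms contribute at most
$$
3K_1R\frac{\Lambda_r}{\Lambda_{r+1}}\Gamma_w\le\frac{\Gamma_w}{2\Lambda_r}
$$
to $\Phi_w$, while the old ones contributed at least $\Gamma_w/\Lambda_r$.

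So no $\Phi_w$ grows. Since $\Gamma_v\ge M_r/K\ge g_v/K$, the nonnegative number $\Phi_v$ drops by at least $g_v/(2K\Lambda_R)>0$. If Step 2 is repeated, it therefore stops after finitely many rounds, and the induction is complete.
\end{proof}

Neither the depth of the tree nor the space $V$ enters the constant. The first fact will remove all assumptions on the nodes, and the second lets us split many stencils at once.

\section{Splitting in Sobolev Spaces}\label{SecSob}
Put $\phi_0:=\lambda$, $x_0:=0$, and $\phi_j(u):=u(x_j)$ for $1\le j\le N$. We call a functional {\em short} if it is a linear combination of at most $k_0$ of the $\phi_j$.

\begin{theorem}\label{theSplit}
There is a constant $C_0=C_0(m,d,p)\ge1$ with the following property. For any linear combinations $\mu^1,\ldots,\mu^n$ of $\phi_0,\ldots,\phi_N$ there are finitely many short functionals $\sigma_i$ and real numbers $c_{ti}$ such that
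\begin{equation}\label{eqsplit}
\mu^t=\sum_ic_{ti}\sigma_i\quad(1\le t\le n),\qquad
\sum_{t,i}|c_{ti}|^{p'}\le C_0^{p'}\sum_t\|\mu^t\|_{U^*}^{p'},
\end{equation}
and
\begin{equation}\label{eqbessel}
\|(\sigma_i(u))_i\|_{\ell_p}\le\|u\|_U\quad\hbox{for all }u\in U.
\end{equation}
The $\sigma_i$ contain only those $\phi_j$ that occur in some $\mu^t$.
\end{theorem}

A tree of disjoint cubes would separate nodes whose weights cancel. We avoid this by sharing each node among many leaves. Overlapping trees of this kind occur in multiscale estimation \cite{IFW}, and trees were brought into Sobolev extension problems by \cite{FK,CI}, see also \cite{Planar}.

\begin{proof}
Let $V$ be $\R^n$ with the $\ell_{p'}$ norm. Write $\mu=(\mu^1,\ldots,\mu^n)=\sum_j\mu_j\phi_j$ with $\mu_j\in V$, omit all $j$ with $\mu_j=0$, and put $\|\mu\|^{p'}:=\sum_t\|\mu^t\|_{U^*}^{p'}$. We can assume $\|\mu\|>0$.

{\em The trees.}
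Fix a smooth $\theta\ge0$, supported in $[-1,1]^d$ and equal to $1$ near the origin, whose integer translates sum to $1$. For $Q=2^{-l}(j+[-3,3]^d)$ let $\theta_Q:=\theta(2^l\cdot-j)$. For a sequence $v=(Q_0,\ldots,Q_l)$ of boxes of levels $0,\ldots,l$ let
$$
\psi_v:=\theta_{Q_0}\cdots\theta_{Q_l},\qquad Q_v:=Q_l.
$$
If $\psi_v\ne0$, the supports of consecutive factors meet, and this forces $Q_0\supset\cdots\supset Q_l$. Each $\psi_v$ is constant near the origin, and it is the sum of the $\psi_w$ over all prolongations $w$ of $v$ by one box.

Let $L$ be a large integer. As leaves we take the pairs $\ell=(w,j)$, where $w$ ends at level $L+1$ and $\psi_w(x_j)\ne0$. Such a leaf has the box $Q_w$, the functional $\phi_\ell:=\phi_j$ and the load $\mu(\ell):=\psi_w(x_j)\mu_j$. Its ancestors, the {\em inner} vertices, are the proper initial parts of $w$. This defines finitely many box trees. We have $\mu=\sum_\ell\mu(\ell)\phi_\ell$, and at each inner vertex
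$$
\mu_v(P)=\sum_j\psi_v(x_j)\phi_j(P)\mu_j=\mu(\psi_vP).
$$

{\em The moments.}
Fix a box $Q$ of level $l$. For $l'\le l$, only boundedly many $\theta_{Q'}$ of level $l'$ are nonzero on $Q$. Comparing them to their values at the center of $Q$ gives $\sum_{Q'}|\theta_{Q'}|_Q\le1+C2^{l'-l}$. By submultiplicativity,
$$
\sum_{v:\,Q_v=Q}|\psi_v|_Q\le\prod_{l'=0}^l(1+C2^{l'-l})\le C.
$$
Here and below, sums over $v$ run over inner vertices. Since $|P|_Q\le C\|P\|_{L_\infty(Q)}$ on $\Pol$, we get
$$
\sum_{v:\,Q_v=Q}\|\mu\|_v\le C{\cal M}_Q(\mu),\qquad
{\cal M}_Q(\mu):=\sup\{\|\mu(\varphi)\|:\varphi\hbox{ is a bump for }Q\}.
$$
Applying $\mu^t$ to the sums in \eqref{eqatom} shows that the sequence $2^{-l(Q)\nu}{\cal M}_Q(\mu^t)$ has $\ell_{p'}$ norm at most $C\|\mu^t\|_{U^*}$. With ${\cal M}_Q(\mu)^{p'}\le\sum_t{\cal M}_Q(\mu^t)^{p'}$, this yields
\begin{equation}\label{eqg}
\Bigl\|\Bigl(2^{-l(Q)\nu}\sum_{v:\,Q_v=Q}g_v\Bigr)_Q\Bigr\|_{\ell_{p'}}\le C\|\mu\|
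\end{equation}
for $g_v=\|\mu\|_v$. There are finitely many vertices, so we can increase these $g_v$ slightly to make them positive, and keep \eqref{eqg} with twice the constant. At the leaves we take $g_\ell:=\|\mu\|_\ell$. This is positive, since no $\phi_j$ vanishes on $\Pol$.

Now apply Theorem \ref{theTree} to each tree, drop vanishing summands, and normalize to $\|c_i\|=1$. We identify each scalar load $\sigma_i$ with the short functional $\sum_\ell\sigma_i(\ell)\phi_\ell$ on $U$. Then $\mu=\sum_ic_i\sigma_i$, and \eqref{eqtree} at the leaves gives
\begin{equation}\label{eqleaves}
\sum_i\sum_\ell|\sigma_i(\ell)|\le C\sum_\ell\|\mu(\ell)\|=C\sum_j\|\mu_j\|.
\end{equation}

{\em The action on functions.}
For $u\in U$ let $P_v\in\Pol$ be a best uniform approximation to $u$ on $Q_v$. Denote the parent of $v$ by $v^-$, with $P_{v^-}:=0$ at the roots. Telescoping gives
$$
\sigma_i(u)=\sum_v(\sigma_i)_v(P_v-P_{v^-})+\sum_\ell\sigma_i(\ell)\,\phi_\ell(u-P_{\ell^-}).
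$$
Since $Q_{v^-}\subset3Q_v$, we have $\|P_v-P_{v^-}\|_{L_\infty(Q)}\le2\cdot2^{-l(Q)\nu}\omega_Q(u)$ for $Q=Q_v$, and this also holds at the roots.

For the second sum, fix $0<\gamma<\min(1,\nu-s)$. If $\ell=(w,j)$, the Taylor polynomial $P$ of degree $s$ of $u$ at $x_j$ lies in $\Pol$ and has $\phi_j(P)=\phi_j(u)$. On $Q_{\ell^-}$ it differs from $u$, and hence from $P_{\ell^-}$, by ${\cal O}(2^{-L(s+\gamma)})\|u\|_U$. Markov's inequality yields $|\phi_\ell(u-P_{\ell^-})|\le\eta_L\|u\|_U$ with positive numbers $\eta_L={\cal O}(2^{-L\gamma})$ that do not depend on $u$ or $\ell$.

Let $\kappa$ run over all boxes and one extra index $*$, and define
$$
b_{iQ}:=2\cdot2^{-l(Q)\nu}\sum_{v:\,Q_v=Q}\|\sigma_i\|_v,\qquad
b_{i*}:=\eta_L\sum_\ell|\sigma_i(\ell)|,\qquad\omega_*(u):=\|u\|_U.
$$
We have shown $|\sigma_i(u)|\le\sum_\kappa b_{i\kappa}\omega_\kappa(u)$. Take $L$ so large that $\eta_L\sum_j\|\mu_j\|\le\|\mu\|$. Then \eqref{eqtree}, \eqref{eqg} and \eqref{eqleaves} show that the sums $B_\kappa:=\sum_ib_{i\kappa}$ satisfy $\|B\|_{\ell_{p'}}\le C\|\mu\|$.

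{\em Normalization.}
The rest is Schur's test. Omit all $\kappa$ with $B_\kappa=0$, and put $y_i:=\sum_\kappa b_{i\kappa}B_\kappa^{p'-1}>0$, so that $\sum_iy_i=\|B\|_{\ell_{p'}}^{p'}$. For $p<\infty$, H\"older's inequality and \eqref{eqosc} give
$$
\sum_i\bigl|y_i^{-1/p'}\sigma_i(u)\bigr|^p\le\sum_i\sum_\kappa\frac{b_{i\kappa}}{B_\kappa}\,\omega_\kappa(u)^p
=\sum_\kappa\omega_\kappa(u)^p\le C^p\|u\|_U^p.
$$
For $p=\infty$ we directly have $|\sigma_i(u)|/y_i\le C\|u\|_U$. Dividing $\sigma_i$ by $Cy_i^{1/p'}$ and multiplying $c_i$ by the same number proves \eqref{eqsplit} and \eqref{eqbessel}.
\end{proof}

Passing to an equivalent norm only changes $C_0$. The same is true for passing to $W_2^m(\Omega)$ on a bounded Lipschitz domain that contains the origin and the nodes. Thus the Hilbert space results of Sections \ref{SecOpt} and \ref{SecNorm} also hold for Wendland kernels and for local Sobolev spaces, with constants that depend on the kernel or the domain.

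\section{Optimal Sparse Stencils}\label{SecOpt}
Now let $U=W_2^m(\R^d)$. Kernel interpolation on $X$ is the orthogonal projector $\Pi$ onto the complement of the functions that vanish on $X$. The optimal error functional is $\epsilon^*(u):=\epsilon_{a^*}(u)=\lambda(u-\Pi u)$, and its Riesz representer $u^*$ satisfies
\begin{equation}\label{eqfool}
u^*|_X=0,\qquad\|u^*\|_U=e_X,\qquad\lambda(u^*)=e_X^2.
\end{equation}
Since no stencil can see $u^*$, no random stencil on $X$ has an error below $e_X$. This lower bound is attained with boundedly many nodes:

\begin{theorem}\label{theMain}
There is an integer $k=k(m,d)$ such that for all finite $X\subset\R^d$, all $\lambda$ of order $s<m-d/2$ and all $n\ge k$ there is an $n$-sparse random stencil $a$ on $X$ with $\E\,a=a^*$ and
\begin{equation}\label{eqrms}
\E\,|\epsilon_a(u)|^2\le e_X^2\Bigl(\|u-\Pi u\|_U^2+\frac kn\|\Pi u\|_U^2\Bigr)\le e_X^2\|u\|_U^2
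\quad\hbox{for all }u\in U.
\end{equation}
In particular, its error is exactly $e_X$.
\end{theorem}
\begin{proof}
If $e_X=0$, then $\lambda$ is a multiple of the evaluation at a node, and there is nothing to prove. Otherwise Theorem \ref{theSplit} gives $\epsilon^*=\sum_ic_i\sigma_i$ with $c_i\neq0$ and $H:=\sum_ic_i^2\le C_0^2e_X^2$. Let $\zeta$ be the random functional that equals $H\sigma_i/c_i$ with probability $c_i^2/H$. By \eqref{eqbessel},
$$
\E\,\zeta=\epsilon^*,\qquad\E\,|\zeta(u)|^2=H\sum_i|\sigma_i(u)|^2\le C_0^2e_X^2\|u\|_U^2.
$$
The coefficient of $\lambda$ in $\zeta$ is $\tau:=\zeta(u^*)/e_X^2$ by \eqref{eqfool}. Therefore $\E\,\tau=1$ and $1\le\E\,\tau^2\le C_0^2$.

An error functional must have this coefficient equal to one. Let $\zeta'$ be independent of $\zeta$, and distributed like $\zeta/\tau$ after the probabilities have been multiplied by $\tau^2/\E\,\tau^2$. It contains $\lambda$ with coefficient one, and $\E\,|\zeta'(u)|^2\le\E\,|\zeta(u)|^2$. Hence
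$$
\epsilon_{a'}:=\zeta+(1-\tau)\zeta'
$$
is the error functional of a $2k_0$-sparse random stencil $a'$. By independence, its mean is $\epsilon^*$, and
$$
\bigl(\E\,|\epsilon_{a'}(u)|^2\bigr)^{1/2}\le(C_0+C_0^2)\,e_X\|u\|_U\le2C_0^2\,e_X\|u\|_U.
$$
The deviation $\epsilon_{a'}-\epsilon^*$ depends only on nodal values, and $\epsilon^*(\Pi u)=0$. Its value on $u$ is therefore $\epsilon_{a'}(\Pi u)$, and the variance of $\epsilon_{a'}(u)$ is at most $4C_0^4e_X^2\|\Pi u\|_U^2$.

Put $k:=\lceil16k_0C_0^4\rceil$. As in Maurey's sampling argument \cite{Pisier}, let $a$ be the average of $\lfloor n/(2k_0)\rfloor\ge n/(4k_0)$ independent copies of $a'$. It is $n$-sparse, and the variance of $\epsilon_a(u)$ is at most $(k/n)e_X^2\|\Pi u\|_U^2$. The squared mean is $|\epsilon^*(u)|^2\le e_X^2\|u-\Pi u\|_U^2$. Adding the two gives \eqref{eqrms}.
\end{proof}

Note why nothing is lost. The optimal stencil errs only on $u-\Pi u$, the sampling errs only on $\Pi u$, and these two parts are orthogonal. For a single fixed stencil, the worst function $u$ may adapt to the selected nodes, and then there is a price to pay.

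\begin{corollary}\label{corDet}
Inequality \eqref{eqdet} holds for all $X$, all $\lambda$ and all $n\ge k$.
\end{corollary}
\begin{proof}
Let $u_1,\ldots,u_N$ be an orthonormal basis of the range of $\Pi$. On its orthogonal complement, $\epsilon_a$ agrees with $\epsilon^*$. So \eqref{eqrms} gives
$$
\E\,\|\epsilon_a\|_{U^*}^2=e_X^2+\sum_{t=1}^N\E\,|\epsilon_a(u_t)|^2\le e_X^2(1+kN/n),
$$
and some realization is at least as good as the mean.
\end{proof}

\section{Polyharmonic Kernels}\label{SecPH}
Since $k$ does not depend on the scale of $X$, we can pass to the Beppo-Levi seminorm
$|u|_m^2:=\int|\hat u(\omega)|^2\|\omega\|_2^{2m}\,d\omega$.
In this section, $u$ runs over the Schwartz functions. Put
$$
e_X^{BL}:=\inf_{a\in\R^N}\ \sup_{|u|_m\le1}|\epsilon_a(u)|.
$$
If $X$ allows exactness on polynomials of order $\lfloor m-d/2\rfloor+1$, this is finite, and it is the error of the optimal polyharmonic stencil of \cite{DS}.

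\begin{corollary}\label{corPH}
Let $\lambda$ be homogeneous of order $s$, and let $e_X^{BL}<\infty$. Then there is a $k$-sparse random stencil $a$ on $X$ that is almost surely exact on polynomials of order $\lfloor m-d/2\rfloor+1$ and satisfies
$$
\Bigl(\E\,\Bigl|\lambda(u)-h^{-s}\sum_ja_ju(hx_j)\Bigr|^2\Bigr)^{1/2}\le e_X^{BL}\,h^{m-s-d/2}\,|u|_m
\quad\hbox{for all }u\hbox{ and }h>0.
$$
\end{corollary}
\begin{proof}
Because of $|u(h\cdot)|_m=h^{m-d/2}|u|_m$, it suffices to treat $h=1$. The norms
$$
\|u\|_{(t)}^2:=\int|\hat u(\omega)|^2(t^2+\|\omega\|_2^2)^m\,d\omega=t^{2m-d}\|u(\cdot/t)\|_U^2,\qquad0<t\le1,
$$
decrease to $|u|_m^2$ for $t\to0$, so their optimal errors are at most $e_X^{BL}$. Theorem \ref{theMain} on $tX$ provides $k$-sparse random stencils $a(t)$ on $X$ with $\E\,|\epsilon_{a(t)}(u)|^2\le(e_X^{BL})^2\|u\|_{(t)}^2$. Inserting functions that are $1$ at one node and $0$ at the others shows that the second moments of $a(t)$ are bounded. Along some sequence $t\to0$, the $a(t)$ therefore converge in distribution. The limit $a$ is $k$-sparse, and Fatou's lemma gives the asserted bound.

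Let $P$ be a monomial of degree at most $m-d/2$. For $\rho\to\infty$, the functions $P\,\theta(\cdot/\rho)$ are bounded in $|\cdot|_m$ and tend to zero weakly, because their Fourier transforms concentrate at the origin. By Mazur's lemma, there are convex combinations that tend to zero in $|\cdot|_m$ and agree with $P$ near $X\cup\{0\}$. Thus $\E\,|\epsilon_a(P)|^2=0$.
\end{proof}

So scalable stencils on $k$ nodes attain the rate of \cite{DS} together with the best Beppo-Levi factor that the full node set allows.

\section{Sparse Norm Evaluation}\label{SecNorm}
We return to general $p$ and consider the norm
$$
\|f\|_X:=\inf\{\|u\|_U:u\in U,\ u|_X=f\}
$$
of data $f\in\R^N$. Its dual space consists of the nodal functionals with their $U^*$ norm. The functional $\lambda$ does not occur in this section.

\begin{theorem}\label{theNorm}
For each finite $X\subset\R^d$ there are finitely many linear functionals $\sigma_i$, each depending on the values at no more than $k_0$ nodes, such that
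$$
\frac1{4C_0}\|f\|_X\le\|(\sigma_i(f))_i\|_{\ell_p}\le\|f\|_X\quad\hbox{for all }f\in\R^N.
$$
\end{theorem}
\begin{proof}
Call a finite family of short nodal functionals {\em admissible} if it satisfies \eqref{eqbessel}, which is the upper bound. Choose $f_1,\ldots,f_n$ on the unit sphere of $\|\cdot\|_X$ such that each point of the sphere is within $1/(4C_0)$ of one of them. By the triangle inequality, it suffices to find an admissible family with $\|(\sigma_i(f_t))_i\|_{\ell_p}\ge1/(2C_0)$ for all $t$. Let $\mu_t$ be a nodal functional of norm one with $\mu_t(f_t)=1$.

For $p=\infty$, Theorem \ref{theSplit} applied to $\mu_t$ alone gives an admissible family with $1\le C_0\max_i|\sigma_i(f_t)|$. The union of these $n$ families does the job.

For $p<\infty$, take weights $\rho_t\ge0$ with sum one, and split the functionals $\rho_t^{1/p'}\mu_t$ simultaneously. We get an admissible family with
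\begin{equation}\label{eqavg}
1=\sum_{t,i}c_{ti}\,\rho_t^{1/p}\sigma_i(f_t)\le C_0\Bigl(\sum_t\rho_t\sum_i|\sigma_i(f_t)|^p\Bigr)^{1/p}.
\end{equation}
The vectors $(\sum_i|\sigma_i(f_t)|^p)_t\in\R^n$ of all admissible families form a convex set, since families can be rescaled and joined. Suppose that it misses the open orthant where all components exceed $(2C_0)^{-p}$. Then a separating hyperplane provides weights $\rho_t$ for which the weighted mean of the components is at most $(2C_0)^{-p}$ on the whole set. This contradicts \eqref{eqavg}.
\end{proof}

\begin{corollary}\label{corMatrix}
Let $A_X$ be the matrix of the reproducing kernel of $W_2^m(\R^d)$ on any $N$ distinct nodes. There is a $4N\times N$ matrix $S$ with at most $k_0$ nonzero entries per row such that all eigenvalues of $S^TSA_X$ lie in $[(12C_0)^{-2},1]$. Equivalently, \eqref{eqsparse} holds with $c=(12C_0)^{-2}$.
\end{corollary}
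\begin{proof}
For $p=2$ we have $\|f\|_X^2=f^TA_X^{-1}f$. By the theorem of Batson, Spielman and Srivastava \cite{BSS}, any finite sum of squares of linear forms on $\R^N$ can be given nonnegative weights, at most $4N$ of them nonzero, such that the weighted sum lies between $1/9$ and $1$ times the original one. Apply this to Theorem \ref{theNorm}.
\end{proof}

With the sparse preconditioner $S^TS$, conjugate gradients reduce the energy norm of the error by a given factor in a number of steps that is bounded independently of $N$ and of the positions of the nodes.

\begin{corollary}\label{corZyg}
Let $U=B^m_{\infty,\infty}(\R^d)$ with $m>0$, and let $f$ be a real function on an arbitrary set $Z\subseteq\R^d$. If each restriction of $f$ to at most $k_0$ points has an extension of norm at most $1$ in $U$, then $f$ has an extension of norm at most $C$.
\end{corollary}
\begin{proof}
For finite $X\subseteq Z$, the functionals of Theorem \ref{theNorm} satisfy $|\sigma_i(f)|\le1$, and so $\|f\|_X\le4C_0$. In the equivalent norm defined by $q$-th differences, closed balls of $U$ are compact under pointwise convergence, by the Arzel\`a-Ascoli theorem. The finite intersection property gives the assertion.
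\end{proof}

For non-integer $m$ this is Fefferman's theorem \cite{F2}, and for $m=1$ it is Shvartsman's \cite{Sh87}. We know of no earlier proof for the multivariate Zygmund spaces of integer order $m\ge2$.

\section{An Example}\label{SecExa}
We now show that chance cannot be removed from Theorem \ref{theMain}. The nodes will form a very flat zigzag, so that each short piece of it contains the same small amount of information on the transversal derivative. Nearly collinear points were also used in \cite{FILs} to rule out extension operators of bounded depth for $p>2$.

\begin{theorem}\label{theLower}
Let $d\ge2$, $m>d/2+1$ and $\lambda(u)=\partial_2u(0)$. For each $N$ there is a set $X$ of $N$ nodes such that, in $W_2^m(\R^d)$,
$$
e_Y\ge c\sqrt{N/n}\;e_X>0\quad\hbox{for all }1\le n\le N\hbox{ and all }Y\subseteq X\hbox{ with }|Y|\le n.
$$
\end{theorem}
\begin{proof}
Since $e_Y\ge e_X>0$ always holds, we can assume $N\ge2q$. We have $\nu=m-d/2>1$. For a small $\delta=2^{-l}$ take
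$$
x_j:=(j\delta,(-1)^j\delta^\nu,0,\ldots,0),\qquad\bar x_j:=(j\delta,0,\ldots,0),\qquad1\le j\le N.
$$
If $\delta$ is so small that $\theta=1$ on $X$, the function
$$
u(y):=y_2\,\theta(y)-\sum_{x_j\in Y}(-1)^j\delta^\nu\,\theta(2(y-x_j)/\delta)
$$
vanishes on $Y$ and has $\lambda(u)=1$. By \eqref{eqatom}, its norm is at most $C\sqrt n$. Thus $e_Y\ge c/\sqrt n$.

To bound $e_X$ from above, consider the local stencils
$$
S_j(u):=2^{-q}\delta^{-\nu}\sum_{t=0}^q(-1)^{j+t}\binom qtu(x_{j+t}),\qquad1\le j\le N-q.
$$
Let $\|u\|_U\le1$. The gradient of $u$ is H\"older continuous with some exponent $\gamma>0$, and therefore
$$
u(x_i)=u(\bar x_i)+(-1)^i\delta^\nu\bigl(\lambda(u)+{\cal O}((N\delta)^\gamma)\bigr).
$$
If $\Delta_ju$ is the $q$-th difference of $u$ on $\bar x_j,\ldots,\bar x_{j+q}$, this gives
$$
|\lambda(u)-S_j(u)|\le C(N\delta)^\gamma+\delta^{-\nu}|\Delta_ju|.
$$
Each $\Delta_j$ vanishes on $\Pol$ and lives in a box of level $l-q$, and each such box is needed for boundedly many $j$. So \eqref{eqosc} yields $\sum_j|\Delta_ju|^2\le C\delta^{2\nu}$. Once $\delta$ is small enough,
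\begin{equation}\label{eqzig}
\frac1{N-q}\sum_{j=1}^{N-q}|\lambda(u)-S_j(u)|^2\le\frac CN.
\end{equation}
The average of all $S_j$ then shows that $e_X\le C/\sqrt N$.
\end{proof}

The example also displays Theorem \ref{theMain} at work. Each single $S_j$ has a worst-case error of at least $c$. But no function can be bad for many of them, and by \eqref{eqzig} a uniformly drawn $S_j$ has error at most $C/\sqrt N$ on just $q+1$ nodes.

\section{Summary and Outlook}\label{SecU}
On every finite node set, the optimal error in $W_2^m(\R^d)$ is attained by random stencils on boundedly many nodes, and the norm of the minimal interpolant is determined up to a constant by ${\cal O}(N)$ short stencils. For fixed stencils on $n$ of $N$ nodes, the worst loss has the exact order $\sqrt{N/n}$ if $d\geq2$ and $m>d/2+1$.

These are existence results. Our $k$ is far too large for practical use, and the construction starts from the full optimal stencil. A fast way to draw the sparse stencils, or to assemble the matrix of Corollary \ref{corMatrix}, remains to be found. The smallest possible lengths are unknown as well. They cannot be small in general, since the sharp number of points for the Zygmund space of order one is $3\cdot2^{d-1}$ \cite{Sh87}.

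Finally, we did not treat the spaces $W_p^m$ with integer $m$ and $p\ne2$, which are not Besov spaces. And for meshless methods our results concern consistency only. The stability of the linear systems built from these stencils is a separate question.

\end{document}
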